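\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cone}{cone}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\MP}{\textsc{MomentPolytope}}

\title{Membership in moment polytopes is in P\\ for groups with simple factors of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

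\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides exact membership in the moment polytope of a unitary representation of a compact, connected Lie group. It runs in polynomial time for every representation of every group whose simple factors have bounded rank, with no restriction on the number of factors, the central torus, or the point tested. It also runs in polynomial time for a large class of representations with factors of unbounded rank, including all quivers for the classical groups, and it takes subexponential time on all inputs. This proves the conjecture of B\"urgisser, Christandl, Mulmuley and Walter for these classes, in which saturation fails and the weight margin can be exponentially small. The case of three Young diagrams of unbounded height is not settled.
\end{abstract}

\section{Introduction and summary of results}

The moment polytope of a representation records which irreducible representations occur asymptotically in its symmetric powers. It also records which one-body marginals a pure quantum state can have. Horn's problem, the quantum marginal problem and the positivity of stretched Kronecker coefficients are all questions of membership in such a polytope.

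Let $G$ be a compact, connected Lie group and $M$ a finite-dimensional unitary representation. The \emph{moment polytope} is
\[
 \Delta_G(M)=\overline{\{\lambda/k : \lambda \text{ is a highest weight occurring in } \Sym^k(M),\ k>0\}}.
\]
The problem \MP\ asks whether a given rational point $\lambda/k$ lies in $\Delta_G(M)$. B\"urgisser, Christandl, Mulmuley and Walter~\cite{BCMW} placed it in $\mathrm{NP}\cap\mathrm{coNP}$ and raised the conjecture that it is in $\mathrm P$. We use their encoding. The group is given by its Dynkin diagram and central torus, and $M$ by the highest weights of its irreducible summands. Ranks and $\dim M$ are written in unary, and all other numbers in binary. We write $L$ for the input length. We do not need their assumption that $\Delta_G(M)$ has maximal dimension.

Our first result proves the conjecture for arbitrary representations of arbitrary products of small groups.

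\begin{thm}\label{thm:rank}
For every fixed $\rho\ge1$, the problem \MP\ is in $\mathrm P$ for groups whose simple factors have rank at most $\rho$. More precisely, it can be decided deterministically in time $L^{O(\rho\log 2\rho)}$.
\end{thm}

This covers, for example, all representations of $\SU(2)^n\times U(1)^m$, with $n$ and $m$ part of the input. Even with no simple factors, the problem contains linear programming.

Our second result allows large factors. An irreducible representation of a classical simple group has \emph{degree} at most $e$ if its weights are integer vectors of $\ell_1$-norm at most $e$ in the standard coordinates. For $\SU(m)$ we may first choose an extension to $U(m)$. The defining representations and their duals have degree one. The irreducible constituents of tensor products of two of these have degree at most two.

An irreducible representation of $G$ is a tensor product over the simple factors. Among the factors that act nontrivially, delete some classical ones whose degrees add up to at most two. The smallest possible total rank of the remaining factors is the \emph{core rank} of the representation.

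\begin{thm}\label{thm:core}
If every irreducible summand of $M$ has core rank at most $c$, then \MP\ can be decided deterministically in time $L^{O(c+1)}$.
\end{thm}

The case $c=0$ contains all quivers, with oriented cycles and loops allowed, as well as their orthogonal and symplectic versions. For fixed $c$ one may use any number of summands $\CC^a\otimes\CC^{m}\otimes\CC^{m'}$ with $a\le c+1$, sharing their groups in any pattern. A single such summand gives the positivity problem for stretched Kronecker coefficients with one diagram of bounded height. We also obtain a bound for the unrestricted problem.

\begin{cor}\label{cor:subexp}
\MP\ can be decided deterministically in time $2^{O(N^{1/3}\log^2N)}L^{O(1)}$, where $N\le L$ is the largest dimension of an irreducible summand of $M$.
\end{cor}

All three statements come from one algorithm. In Definition~\ref{dfn:kappa} we attach to each irreducible representation a \emph{rounding constant} $\kappa$. It measures how far one must move a hyperplane that nearly contains some weights and roots until it contains them exactly.

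\begin{thm}\label{thm:main}
\MP\ can be decided deterministically in time polynomial in $L$ and in the largest rounding constant of an irreducible summand of $M$.
\end{thm}

\subsection{Discussion of results}

The closest earlier results concern quivers. Chindris, Collins and Kline~\cite{CCK} treated a class of bipartite quivers, and Vergne and Walter~\cite{VW23} all acyclic quivers. They obtain strongly polynomial algorithms by describing each arrow with the Cauchy formula and joining the arrows with the hives of Knutson and Tao~\cite{KT}. Section~\ref{sec:gluing} uses the same idea to join arbitrary summands, with the polytopes of Berenstein and Zelevinsky~\cite{BZ} for the other Lie types. A general summand has no Cauchy formula. Our main task is to replace that formula by an exact separation algorithm.

General moment polytopes have been approached by scaling and geodesically convex optimization~\cite{BFGOWW18,BFGOWW19,DSW}. For a general target point these methods take time polynomial in the inverse accuracy, whereas exact membership requires exponentially small error. The second-order method of~\cite{BFGOWW19} for the target $0$ depends logarithmically on the accuracy. However, it depends polynomially on the inverse weight margin, which can be exponentially large~\cite{FR}. Theorem~\ref{thm:main} avoids these limitations in three ways:
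\begin{itemize}
\item The target is arbitrary. It may lie on, or exponentially close to, walls of the Weyl chamber.
\item Only the individual summands have to be well conditioned. Their interaction is handled by the ellipsoid method.
\item Within a summand, only hyperplanes with few weights on one side matter.
\end{itemize}

The algorithm for one summand moves a vector through all of $M$, rather than through one orbit of the complexified group. It is a quantitative form of two classical principles: the norm square of the moment map has no spurious local minima~\cite{Kirwan,Ness}, and a moment polytope is determined locally by the action near a single point~\cite{Sjamaar}. When first-order progress stalls, we move to a nearby vector fixed by a one-parameter subgroup. There we test the rank condition of Ressayre~\cite{Ressayre} and Vergne and Walter~\cite{VW17}, which underlies the $\mathrm{coNP}$ certificate in~\cite{BCMW}. Full rank gives a violated inequality, and a cokernel vector gives a direction of second-order progress. This is why no random choice is needed.

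We do not prove the full conjecture. For $\CC^m\otimes\CC^m\otimes\CC^m$ our bound on the rounding constant is exponential in $m$. Proposition~\ref{prop:gluing} shows that a polynomial-time separation algorithm for irreducible representations would settle the general problem.

\subsection{Organization of the paper}

Section~\ref{sec:irreducible} gives the separation algorithm for an irreducible representation. Section~\ref{sec:general} deduces Theorem~\ref{thm:main} and then bounds the rounding constants, which proves the other results.

\subsection{Notation and conventions}

Passing to a finite cover, we assume that $G$ is a product of simple groups and circles. We adjoin one more circle, acting on $M$ by scalar multiplication, and from now on call the enlarged group $G$. Let $\g$ be its Lie algebra and $\mathfrak t$ that of a maximal torus. Put $\p=i\g$ and $\fa=i\mathfrak t$, and let $\fa_+$ be the positive Weyl chamber. An invariant inner product identifies $\p$ with its dual. The sum of the negative root spaces in $\g_\CC$ is $\fn_-$. Hermitian inner products are linear in the second argument, and logarithms are binary.

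The \emph{moment map} $\mu\colon M\to\p$ and the \emph{moment cone} are defined by
\[
 \langle\mu(v),x\rangle=\langle v,xv\rangle\quad(x\in\p),\qquad C(M)=\mu(M)\cap\fa_+.
\]
By Mumford's theorem~\cite[Appendix]{Ness}, $C(M)$ is the rational polyhedral cone generated by the highest weights in the symmetric powers of $M$. Thus \MP\ asks whether $(\lambda,k)\in C(M)$.

A \emph{separation algorithm} for $C(M)$ takes a rational point $\lambda\in\fa$. It either reports correctly that $\lambda\in C(M)$, or returns a rational linear form that is nonnegative on $C(M)$ and negative at $\lambda$.

\section{Irreducible representations}\label{sec:irreducible}

In this section $M$ is irreducible of dimension $N\ge2$. (For $N=1$ the cone is an explicit ray.) We replace $G$ by its image in $U(M)$, which changes $C(M)$ only by an explicit rational linear identification. Then $\p$ is a space of Hermitian operators, and its center consists of the real scalars. We use the inner product $\langle x,y\rangle=\tr x^*y$ on $\g_\CC$ and write $|x|$ for its norm. Now $\mu(v)$ is the orthogonal projection of $vv^*$ to $\p$. In particular $|\mu(v)|\le|v|^2$, weights have norm at most $1$, and roots have norm at most $2$.

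We write $a\lesssim b$, or $a=O_N(b)$, if $|a|\le N^{O(1)}b$ with an absolute constant in the exponent. For $x\in\g_\CC$, we denote by $x_\alpha$ its component in the root space of $\alpha$, by $x^{\fa}$ its Cartan component, and by $x^\perp$ the difference $x-x^{\fa}$.

\subsection{Inequalities for the moment cone}

For $H_0\in\fa$, let $M_-$, $M_0$ and $M_{\ge0}$ be the sums of its negative, zero and nonnegative eigenspaces. The following criterion is known~\cite{Ressayre,VW17}. We include the short proof.

\begin{lem}\label{lem:valid}
Suppose that $\fn_-v+M_{\ge0}=M$ for some $v\in M_0$. Then $C(M)\subseteq\cone(\Omega)$, where $\Omega$ is the set of weights of $M_{\ge0}$. In particular $\langle H_0,\cdot\rangle\ge0$ on $C(M)$.
\end{lem}
\begin{proof}
The action map $\exp(\fn_-)\times M_{\ge0}\to M$ is submersive at $(1,v)$, so its image contains an open set. Let $F\in\Sym^k(M)$ be a highest weight vector. The nonzero polynomial $u\mapsto\langle F,u^{\otimes k}\rangle$ is invariant under $\exp(\fn_-)$. Hence it does not vanish identically on $M_{\ge0}$, and the weight of $F$ is a sum of $k$ elements of $\Omega$.
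\end{proof}

Our algorithm finds such elements $H_0$ by rounding.

\begin{dfn}\label{dfn:kappa}
Let $H\in\fa$ and $\eta>0$. An \emph{$\eta$-rounding} of $H$ is an element $H_0\in\fa$ such that, whenever $\gamma$ is a root or a weight of $M$,
\begin{equation}\label{eq:rounding}
 \gamma(H)\ge-\eta\ \Longrightarrow\ \gamma(H_0)\ge0,\qquad
 \gamma(H)\le\eta\ \Longrightarrow\ \gamma(H_0)\le0.
\end{equation}
The \emph{rounding constant} $\kappa=\kappa(M)$ is the least number $\kappa\ge1$ with the following property. For all $H$ and $\eta$ such that at most $\dim\g$ eigenvalues of $H$ on $M$, counted with multiplicity, are less than $-\eta$, there is an $\eta$-rounding with $|H-H_0|\le\kappa\eta$.
\end{dfn}

This is a restricted form of Hoffman's constant~\cite{Hoffman}, and it is finite by Lemma~\ref{lem:hoffman}. We will use \eqref{eq:rounding} in contrapositive form: if $\gamma(H_0)\neq0$, then $\gamma(H)$ has the same sign and $|\gamma(H)|>\eta$.

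\subsection{The distance to an adjoint orbit}

Put $\beta=1/(10N^2)$. In this subsection and the next, we fix $\lambda\in\fa$ with
\[
 \alpha(\lambda)\ge\beta\quad\text{for all positive roots }\alpha.
\]
Let $\Phi(u)$ be the distance from $\mu(u)$ to the adjoint orbit of $\lambda$. The numbers $\alpha(\lambda)$ may be exponentially large and of very different sizes. We therefore need estimates that do not depend on $|\lambda|$ or $|u|$.

Let $a_\alpha=\sqrt{|\alpha(\lambda)|/\beta}\ge1$ for each root $\alpha$, and let $a_0=1$. Let $A$ be the operator on $\g_\CC$ that fixes the Cartan subalgebra and multiplies the root space of $\alpha$ by $a_\alpha$. Define $\|x\|_\pm=|A^{\pm1}x|$, so that $\|x\|_-\le|x|\le\|x\|_+$. Whenever $\alpha$, $\gamma$ and $\alpha+\gamma$ are roots or zero, we have $a_{\alpha+\gamma}\le2a_\alpha a_\gamma$ and $a_\gamma\le2a_\alpha a_{\alpha+\gamma}$. Expanding in root spaces gives
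\begin{equation}\label{eq:brackets}
 \|[y,x]\|_\pm\lesssim\|y\|_+\|x\|_\pm,
 \qquad
 \|[y,\lambda]\|_-=\beta\|y^\perp\|_+ .
\end{equation}
For $\zeta\in\p$ with $\zeta^{\fa}=0$, put
\[
 q(\zeta)=\sum_{\alpha>0}\frac{|\zeta_\alpha|^2}{\alpha(\lambda)}\,\alpha\ \in\fa .
\]
This is the second-order term in the perturbation of eigenvalues. It satisfies
\[
 |q(\zeta)-q(\zeta')|\lesssim(\|\zeta\|_-+\|\zeta'\|_-)\|\zeta-\zeta'\|_- .
\]

\begin{lem}\label{lem:orbit}
There is an absolute constant $c_0$ with the following property. Let $H,d\in\fa$ with $|H|\ge1$. Suppose that $\mu(u)=\lambda+H+d+\zeta$, where $\zeta^{\fa}=0$ and $\|\zeta\|_-\le N^{-c_0}$. Then
\[
 \Phi(u)\le|H|+\frac{\langle H,d+q(\zeta)\rangle}{|H|}+O_N\bigl(|d|^2+\|\zeta\|_-^3\bigr).
\]
\end{lem}
\begin{proof}
Write $s=\|\zeta\|_-$. For $y\in\g$ with zero Cartan component,
\begin{equation}\label{eq:series}
 e^{\ad y}\lambda-\lambda=\sum_{m\ge0}\frac{(\ad y)^m[y,\lambda]}{(m+1)!}.
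\end{equation}
Measure $y$ by $\|\cdot\|_+$ and the right-hand side by $\|\cdot\|_-$. By \eqref{eq:brackets}, the linear term is $\beta$ times an isometry onto the orthogonal complement of $\fa$ in $\p$. The sum of the other terms has Lipschitz constant $O_N(s)$ on the ball $\|y\|_+\le2s/\beta$. By the contraction principle, $(e^{\ad y}\lambda)^\perp=\zeta$ has a solution with $\|y-y_1\|_+\lesssim s^2$. Here
\[
 y_1=\sum_{\alpha>0}\frac{\zeta_\alpha^*-\zeta_\alpha}{\alpha(\lambda)}
\]
solves the linear equation $[y_1,\lambda]=\zeta$. For $h\in\fa$ we have
\[
 \langle h,[y_1,\zeta]\rangle=\tr([h,y_1]\zeta)=-2\langle h,q(\zeta)\rangle.
\]
Since $[y,\lambda]^{\fa}=0$, taking Cartan components in \eqref{eq:series} shows that
$e^{\ad y}\lambda=\lambda+\zeta-q(\zeta)+O_N(s^3)$, with the error lying in $\fa$. Thus $\Phi(u)\le|H+d+q(\zeta)|+O_N(s^3)$. Finally, use $|H+x|\le|H|+\langle H,x\rangle/|H|+|x|^2/2$ with $x=d+q(\zeta)$.
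\end{proof}

\subsection{Either descent or a violated inequality}

The following lemma is the main step. We discuss its finite-precision implementation in section~\ref{sec:algorithm}.

\begin{lem}\label{lem:step}
There is an absolute constant $c_1$ with the following property. Let
\[
 0<\eta\le\min\{N^{-c_1},\,1/(10\sqrt N\kappa)\},\qquad\delta=\eta^7.
\]
Let $v\in M$ and $H=\mu(v)^{\fa}-\lambda$ satisfy $|\mu(v)^\perp|\le\delta^2$ and $1\le|H|\le3$. Then one can construct either
\begin{enumerate}
\item[(a)] a vector $u\in M$ with $\Phi(u)\le|H|-2\delta^3$, or
\item[(b)] an element $H_0\in\fa$ that is nonnegative on $C(M)$, with $|H_0|\le4$ and $\langle H_0,\lambda\rangle\le-1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $J\colon M\to\p$ be the derivative of $\mu$ at $v$. Thus
\[
 \mu(v+w)=\mu(v)+Jw+\mu(w),\qquad\langle Jw,x\rangle=2\operatorname{Re}\langle w,xv\rangle .
\]
We take $c_1$ so large that one factor of $\eta$ absorbs each of the factors $N^{O(1)}$ below.

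\emph{Step 1: first-order descent.}
Equip $M$ with the real inner product
\[
 (w,w')=\operatorname{Re}\langle w,w'\rangle+\langle A^{-1}Jw,A^{-1}Jw'\rangle .
\]
Let $w_0$ be the vector with $(w,w_0)=\langle Jw,H\rangle$ for all $w$. Suppose that $(w_0,w_0)\ge\delta^2$. Let $w$ be the negative multiple of $w_0$ with $(w,w)=\eta^2\delta^2$. Then $|w|$ and $\|Jw\|_-$ are at most $\eta\delta$, and $\langle H,Jw\rangle\le-\eta\delta^2$. Lemma~\ref{lem:orbit} gives
\[
 \Phi(v+w)\le|H|-\eta\delta^2/3+O_N(\eta^2\delta^2),
\]
which implies (a).

We may therefore assume that $(w_0,w_0)<\delta^2$. Put $b=-A^{-2}Jw_0\in\p$. The equation defining $w_0$ says that $2(H+b)v=w_0$. Hence
\begin{equation}\label{eq:b}
 |(H+b)v|\le\delta,\qquad\|b\|_+\le\delta .
\end{equation}

\emph{Step 2: many negative weights.}
Suppose that more than $\dim\g$ eigenvalues of $H$ are less than $-\eta$. Then the sum of the corresponding eigenspaces contains a vector $w$ of norm $\eta^2$ orthogonal to $\g_\CC v$. We have $Jw=0$ and $\langle H,\mu(w)\rangle\le-\eta^5$. Lemma~\ref{lem:orbit} gives $\Phi(v+w)\le|H|-\eta^5/3+O_N(\eta^8)$, which implies (a).

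Otherwise, choose an $\eta$-rounding $H_0$ that minimizes the operator norm of $H-H_0$. This is a linear program, since that norm is the maximum of $|\omega(H-H_0)|$ over the weights $\omega$. By Definition~\ref{dfn:kappa},
\begin{equation}\label{eq:close}
 |H-H_0|\le\sqrt N\kappa\eta\le1/10 .
\end{equation}
This is the only place where $\kappa$ is used.

\emph{Step 3: moving to a fixed vector.}
Let $\fl$ be the centralizer of $H_0$ in $\g_\CC$, and let $\fm$ be its orthogonal complement. Every root $\alpha$ of $\fm$ has $|\alpha(H)|>\eta$. So the map $y\mapsto[y,H]$ from $\g\cap\fm$ to $\p\cap\fm$ has an inverse of norm at most $1/\eta$ with respect to $\|\cdot\|_+$. By \eqref{eq:brackets} and \eqref{eq:b}, the remainder
\[
 e^{\ad y}(H+b)-H-b-[y,H]
\]
has Lipschitz constant $O_N(\eta^6)$ on the ball $\|y\|_+\le2\delta/\eta=2\eta^6$, and it vanishes at $y=0$. The contraction principle gives an element $y\in\g\cap\fm$ of this ball with
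\[
 H':=e^{\ad y}(H+b)\in\fl,\qquad|H'-H|\lesssim\eta^6 .
\]
Put $v_1=e^yv$. Then $|H'v_1|\le\delta$. Equivariance of $\mu$, together with \eqref{eq:brackets} and \eqref{eq:series}, gives $\|\mu(v_1)-\lambda-H\|_-\lesssim\eta^6$.

Let $v_2$ be the orthogonal projection of $v_1$ to $M_0=\ker H_0$. Both $H$ and $H'$ preserve $M_0$ and $M_0^\perp$. On $M_0^\perp$ the eigenvalues of $H$ exceed $\eta$ in absolute value, so those of $H'$ exceed $\eta/2$. Therefore $|v_1-v_2|\le2\eta^6$. Since $H_0v_2=0$, we have $\mu(v_2)\in\fl$. Since $\fl$ preserves $M_0$ and $M_0^\perp$, the element $\mu(v_2)$ is the projection of $\mu(v_1)-\mu(v_1-v_2)$ to $\fl$. It follows that
\begin{equation}\label{eq:fixed}
 v_2\in M_0,\qquad\|\mu(v_2)-\lambda-H\|_-\lesssim\eta^6 .
\end{equation}
The rest of the proof uses no other property of $v_2$.

\emph{Step 4: the rank test.}
We have $\langle H_0,\mu(v_2)\rangle=0$. By \eqref{eq:close} and \eqref{eq:fixed},
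\[
 \langle H_0,\lambda\rangle=-\langle H_0,H\rangle+O_N(\eta^6)\le-1/2 .
\]
If $\fn_-v_2+M_{\ge0}=M$, then (b) follows from Lemma~\ref{lem:valid}.

Otherwise there is a nonzero $w\in M_-$ orthogonal to $\fn_-v_2$. Let $z$ be the orthogonal projection of $wv_2^*$ to $\g_\CC$. Then
\[
 \mu(v_2+w)=\mu(v_2)+z+z^*+\mu(w),\qquad\langle z,x\rangle=\langle w,xv_2\rangle\quad(x\in\g_\CC).
\]
The last expression vanishes when $x$ lies in $\fn_-$, in the Cartan subalgebra, or in a root space with $\alpha(H_0)\ge0$. Thus $z_\alpha\ne0$ only for \emph{positive} roots with $\alpha(H_0)<0$. These roots satisfy $\alpha(H)<-\eta$. Likewise, all eigenvalues of $H$ on $M_-$ are less than $-\eta$.

Scale $w$, and with it $z$, so that
\[
 |w|^2+\sum_{\alpha>0}\frac{|z_\alpha|^2}{\alpha(\lambda)}=\eta^4 .
\]
Then $\|z\|_-\le\eta^2$. Write $\mu(v_2+w)=\lambda+H+d+\zeta$ as in Lemma~\ref{lem:orbit}. By \eqref{eq:fixed}, we have $d=\mu(w)^{\fa}+O_N(\eta^6)$ and $\|\zeta-z-z^*\|_-\lesssim\eta^4$. Therefore
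\[
 \langle H,d+q(\zeta)\rangle
 =\langle w,Hw\rangle+\sum_{\alpha>0}\frac{|z_\alpha|^2}{\alpha(\lambda)}\alpha(H)+O_N(\eta^6)
 \le-\eta^5+O_N(\eta^6).
\]
Lemma~\ref{lem:orbit} now gives $\Phi(v_2+w)\le|H|-\eta^5/3+O_N(\eta^6)$, which implies (a).
\end{proof}

\subsection{The separation algorithm}\label{sec:algorithm}

To iterate Lemma~\ref{lem:step} we must bring $\mu(u)$ back near the Weyl chamber. We use Jacobi's method in the form given by Wildberger~\cite{Wildberger}.

Given $x\in\p$, choose a root $\alpha$ with $|x_\alpha|$ maximal. Remove the components $x_{\pm\alpha}$ by a rotation in the corresponding rank-one subgroup. This rotation preserves the norm of the sum of the other root components. So it multiplies $|x^\perp|^2$ by at most $1-1/N^2$. After $O(N^2\log(2+|x|/\theta))$ rotations we have $|x^\perp|\le\theta$. At most $N^2$ simple reflections then make $x^{\fa}$ dominant.

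The distance between two adjoint orbits is attained at their dominant representatives. Hence this procedure replaces $u$ by a vector $v\in Gu$ with
\begin{equation}\label{eq:jacobi}
 |\mu(v)^\perp|\le\theta,\qquad|\mu(v)^{\fa}-\lambda|\le\Phi(u)+\theta .
\end{equation}
We call this \emph{diagonalizing} $u$, and always take $\theta=\delta^3/4$.

\begin{prop}\label{prop:separation}
For irreducible $M$, the cone $C(M)$ is defined by linear inequalities of encoding length $N^{O(1)}$ each. It has a deterministic separation algorithm whose running time is polynomial in $N$, $\kappa(M)$ and the encoding length of the query.
\end{prop}
\begin{proof}
Let $\lambda^*$ be the query. If it is not dominant, return a simple root that is negative on it. Otherwise rescale it so that $|\lambda^*|\le1$. Let $\sigma\in\fa$ be the traceless element on which every simple root takes the value $1$. Since $M$ is irreducible, consecutive distinct eigenvalues of $\sigma$ differ by $1$. Thus $|\sigma|\le N^2$ and $|\beta\sigma|\le1/10$. For now, assume that we know an admissible $\eta=(N\kappa)^{-O(1)}$ for Lemma~\ref{lem:step}.

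\emph{The iteration.}
Start with $v=0$. In phase $j=0,1,2,\dots$ use the target $\lambda=2^j\lambda^*+\beta\sigma$. As long as $H=\mu(v)^{\fa}-\lambda$ has norm at least $1$, apply Lemma~\ref{lem:step}.
\begin{itemize}
\item In case (a), diagonalize $u$ to obtain the next $v$. By \eqref{eq:jacobi}, this lowers $|H|$ by at least $\delta^3$.
\item In case (b), stop and return $H_0$. This is correct because $2^j\langle H_0,\lambda^*\rangle\le-1/2+4/10<0$.
\end{itemize}
When $|H|<1$, replace $v$ by $\sqrt2v$, diagonalize, and begin the next phase. The rescaling changes $H$ to $2H+\beta\sigma$. So every phase starts with $|H|\le3$ and takes $O(\delta^{-3})$ steps. At the end of phase $j$, the dominant representative of $2^{-j}\mu(v)$ is a point of $C(M)$ within distance $2^{1-j}$ of $\lambda^*$.

\emph{The number of phases.}
Since $C(M)$ is closed, the iteration stops for every dominant $\lambda^*\notin C(M)$. At that point Lemma~\ref{lem:valid} supplies a set of weights $\Omega$ with $C(M)\subseteq\cone(\Omega)$ and $\lambda^*\notin\cone(\Omega)$. Hence $C(M)$ is the intersection of $\fa_+$ with cones generated by weights of $M$. In terms of the fundamental weights and the degree, these weights have integer coordinates of absolute value at most $N$. Cramer's rule now gives the first assertion.

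Consequently, a rational query of encoding length $B$ that lies outside $C(M)$ has distance at least $2^{-(NB)^{O(1)}}$ from it. If $(NB)^{O(1)}$ phases are completed, we may report that $\lambda^*\in C(M)$.

\emph{Choosing $\eta$.}
The algorithm need not know $\kappa$. Start with $\eta=N^{-c_1}$. Whenever the linear program in Step~2 returns an $H_0$ with $|H-H_0|>1/10$, halve $\eta$ and restart. This cannot happen once $\eta\le1/(10\sqrt N\kappa)$.

\emph{Bit complexity.}
By~\cite[section 3.2]{BCMW}, one can compute in polynomial time rational matrices for the Chevalley generators in a weight basis of $M$. The Gram matrix of the invariant inner product is determined up to scale by the rational linear equations $e_\alpha^*=e_{-\alpha}$ for the simple roots. So it too can be computed in polynomial time, and its condition number is at most $2^{N^{O(1)}}$.

We store $v$ with Gaussian dyadic coordinates. Then $H$, $J$, $A^2$, $w_0$, $b$ and $H_0$ have rational coordinates, and the tests in Steps~1 and~2 are exact. In phase $j$ we have $|v|^2=\tr\mu(v)\lesssim2^j$ and $a_\alpha^2\lesssim2^j$. Thus $\mu$ and $\Phi$ are Lipschitz on the relevant ball, in each of our norms, with constants of logarithm $(N+j)^{O(1)}$.

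The contraction in Step~3 converges geometrically. The normalizations and Jacobi rotations require only elementary functions and exponentials of skew-Hermitian operators of norm $N^{O(1)}$. All of these can be evaluated to $P$ bits in time polynomial in $P$ and the size of the data. Choose $P$ to be a sufficiently large polynomial in $N$, $j$ and $\log(1/\delta)$.

We round $v_2$ to $P$ bits \emph{inside} the coordinate subspace $M_0$. This preserves \eqref{eq:fixed}, so the rank test and the cokernel vector in Step~4 can be computed exactly. We also round each new iterate to $P$ bits. The total numerical error in $\mu$ and $\Phi$ is then less than $\delta^3/4$ per step, which the estimates above allow. The rounding keeps the encoding length polynomial throughout.
\end{proof}

If $\lambda^*\in C(M)$, the same iteration finds a vector $v$ with $|\mu(v)-\lambda^*|\le\varepsilon$. The time is polynomial in $N$, $\kappa(M)$, the encoding length of $\lambda^*$ and $\log(1/\varepsilon)$.

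\section{The general membership problem}\label{sec:general}

\subsection{Reduction to irreducible representations}\label{sec:gluing}

Let $\mathcal O_\lambda\subseteq\p$ be the adjoint orbit of $\lambda$, and put
\[
 \Gamma=\{(\lambda,\lambda',\lambda'')\in\fa_+^3:\lambda\in\mathcal O_{\lambda'}+\mathcal O_{\lambda''}\}.
\]
This is the rational polyhedral cone generated by the triples of dominant weights for which $V_\lambda$ occurs in $V_{\lambda'}\otimes V_{\lambda''}$; see, e.g.,~\cite{BS}.

\begin{lem}[\cite{KT,BZ}]\label{lem:horn}
The cone $\Gamma$ is a coordinate projection of the solution set of a system of linear inequalities that can be written down in time polynomial in the rank of $G$.
\end{lem}
\begin{proof}
The cone is a product over the factors of $G$. For a circle the condition is $\lambda=\lambda'+\lambda''$. For a simple factor, the tensor product multiplicity is the number of integer vectors $t$ satisfying an explicit system that is homogeneous and linear in $(\lambda,\lambda',\lambda'',t)$. Systems of polynomial size are given in~\cite{KT} for type $A$, and in~\cite[section 2.3]{BZ} for types $B$, $C$ and $D$. Each exceptional type has a fixed system~\cite[section 2.2]{BZ}. Add the dominance inequalities. Every rational solution has an integral multiple, so the projection of the real solution set is $\Gamma$.
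\end{proof}

\begin{prop}\label{prop:gluing}
Let $M=M_1\oplus\dots\oplus M_p$ be a decomposition into irreducible representations. Membership in $C(M)$ can be decided in deterministic polynomial time with separation oracles for $C(M_1),\dots,C(M_p)$.
\end{prop}
\begin{proof}
We may take the decomposition to be orthogonal. Then $\mu(v_1+\dots+v_p)=\sum_j\mu(v_j)$ for $v_j\in M_j$. Each set $\mu(M_j)$ is the union of the orbits $\mathcal O_{\lambda_j}$ with $\lambda_j\in C(M_j)$. By induction on $p$, we have $\lambda\in C(M)$ if and only if there are $\lambda_j,\nu_j\in\fa_+$ with
\begin{equation}\label{eq:gluing}
\begin{gathered}
 \nu_1=\lambda_1,\qquad\nu_p=\lambda,\qquad\lambda_j\in C(M_j)\quad(1\le j\le p),\\
 (\nu_j,\nu_{j-1},\lambda_j)\in\Gamma\quad(2\le j\le p).
\end{gathered}
\end{equation}

With the auxiliary variables of Lemma~\ref{lem:horn}, these conditions define a polyhedron in a space of polynomial dimension. By the first assertion of Proposition~\ref{prop:separation}, it is defined by inequalities of polynomial encoding length. Here the binary central characters enter only through the linear identifications made at the start of section~\ref{sec:irreducible}.

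To separate a point from this polyhedron, we check the explicit inequalities and call the $p$ oracles. The ellipsoid method decides nonemptiness of a rational polyhedron in oracle-polynomial time, given a separation oracle and a bound on the encoding length of its defining inequalities~\cite[section 6.4]{GLS}. The polyhedron need not be bounded or full-dimensional.
\end{proof}

Propositions~\ref{prop:separation} and~\ref{prop:gluing} prove Theorem~\ref{thm:main}. It remains to bound the rounding constant. For the rest of the paper $M$ is again irreducible of dimension $N\ge2$, with the conventions of section~\ref{sec:irreducible}. We use the following form of Hoffman's bound.

\begin{lem}[{\cite[Theorem 10.5]{Schrijver}}]\label{lem:hoffman}
Let $R$ be a real matrix with $r$ columns. Suppose that the inverse of every nonsingular square submatrix has entries of absolute value at most $B$. If $\eta\ge0$ and $Rx\le\eta$ coordinatewise, then there is an $x_0$ with $Rx_0\le0$ and $\|x-x_0\|_\infty\le rB\eta$.
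\end{lem}

The conditions \eqref{eq:rounding} on $H_0$ form such a homogeneous system, and $H$ violates each of them by at most $\eta$. In the coordinates chosen below, weights have entries $O_N(1)$ and there are $O_N(1)$ columns. So the lemma gives $|H-H_0|\lesssim B\eta$.

\subsection{Simple factors of bounded rank}

\begin{lem}\label{lem:rank}
If the simple factors of $G$ have rank at most $\rho$, then $\kappa(M)\le N^{O(\rho\log2\rho)}$.
\end{lem}
\begin{proof}
Write $M$ as a tensor product of $k$ nontrivial irreducible representations of simple groups. Let their dimensions be $N_i$ and the ranks of the groups $\rho_i$. Then $\prod_iN_i=N$, $2^k\le N$, $\rho_i<N_i$ and $\dim\g=O(\rho^2k)$.

Let $H$ and $\eta$ be as in Definition~\ref{dfn:kappa}. By Weyl symmetry we may assume that $H$ is dominant. As coordinates we use the values $x_j=\alpha_j(H)\ge0$ of the simple roots, together with the number $D$ for which the lowest weight has value $-D$. Every weight has the form
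\[
 \omega(H)=n\cdot x-D,\qquad n=(n^{(1)},\dots,n^{(k)}).
\]
The blocks $n^{(i)}$ range independently over sets of nonnegative integer vectors. The $i$th set contains $0$, and its vectors have entries less than $N_i$. Each root involves only one block, with coefficients of absolute value at most $6$.

\emph{A subsystem with small minors.}
Suppose first that $D\ge10\eta$. Let $R$ be the matrix whose rows are the roots and the weights with $n\cdot x\le1.1D$. Call the $i$th factor \emph{light} if some nonzero $n^{(i)}$ satisfies $n^{(i)}\cdot x^{(i)}\le0.4D$. Let $\ell$ be the number of light factors.

Each pair of light factors gives a different weight with value at most $-0.2D<-\eta$. Therefore $\binom\ell2\le\dim\g$, and $\ell=O(\rho\sqrt k)$. This implies
\begin{equation}\label{eq:light}
 \ell^{\ell}\le2^{O(k\log2\rho)} .
\end{equation}
Indeed, \eqref{eq:light} follows from $\ell\le k$ when $\ell\le\rho^4$. Otherwise $\rho<k^{1/4}$, so $\ell=O(k^{3/4})$.

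Every row of $R$ involves at most two factors that are not light. Divide the columns of the $i$th block by $6\rho_iN_i$, and divide those of the light blocks by a further factor $\ell$. Every row now has $\ell_1$-norm at most $4$. By Hadamard's inequality and \eqref{eq:light}, all minors of $R$ are bounded in absolute value by
\[
 4^{\rho k+1}\,\ell^{\rho\ell}\prod_i(6N_i^2)^{\rho}\le N^{O(\rho\log2\rho)} .
\]
Since $R$ is integral, the same bound holds for the entries of the inverses of its nonsingular submatrices. Lemma~\ref{lem:hoffman} gives an $H_0$ that satisfies \eqref{eq:rounding} for the rows of $R$, with $|H-H_0|\le\kappa_1\eta$. Here $\kappa_1=N^{O(\rho\log2\rho)}\ge1$ can be chosen to depend only on $N$ and $\rho$.

\emph{The case $D\ge10\kappa_1\eta$.}
Every omitted weight has $\omega(H)>0.1D\ge\kappa_1\eta\ge\eta$, and hence $\omega(H_0)\ge0$. So $H_0$ is an $\eta$-rounding.

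\emph{The case $D<10\kappa_1\eta$.}
Here we define $H_0$ directly. Replace every $x_j\le11\kappa_1\eta$ by zero, and replace $D$ by zero if $D\ge-\eta$. Then $|H-H_0|\lesssim\kappa_1\eta$, and all weights and positive roots are nonnegative on $H_0$.

A positive root with $\alpha(H)\le\eta$ involves only coordinates that were set to zero. A weight with $\omega(H)\le\eta$ forces $D\ge-\eta$ and $n\cdot x\le11\kappa_1\eta$, so it also vanishes on $H_0$. Thus $H_0$ is an $\eta$-rounding in this case too.
\end{proof}

Theorem~\ref{thm:rank} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:rank}.

\subsection{Summands of bounded core rank}

\begin{lem}\label{lem:core}
If $M$ has core rank $c$, then $\kappa(M)\le N^{O(c+1)}$.
\end{lem}
\begin{proof}
Use the standard coordinates for the deleted classical factors. For $\SU(m)$ these are the $m$ coordinates of $U(m)$. The additional central direction acts on $M$ by scalars, so it still maps into $\fa$. Use the $c$ simple roots of the remaining factors and one scalar as the other coordinates. The matrix of all weights and roots then has the form $(S\mid T)$. Here $S$ is integral with rows of $\ell_1$-norm at most $2$, and $T$ has $c+1$ columns with integer entries $O(N)$.

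Let $S_1$ be a nonsingular square submatrix of $S$. We claim that the entries of $S_1^{-1}$ lie in $\frac12\mathbb Z$ and have absolute value at most $3$. This is a standard property of bidirected graphs. Join two columns when a row is nonzero in both. Each connected component has as many rows as columns, so its rows form a spanning tree together with one further row. Consider the equation $S_1x=e$ with $e$ a standard basis vector. Within a component, the tree expresses each unknown as $\pm x_1$ plus an element of $\{0,\pm1\}$. The further row then reads $mx_1=m'$, with $m\in\{\pm1,\pm2\}$ and an integer $|m'|\le2$. This proves the claim.

After permuting rows, any nonsingular square submatrix of $(S\mid T)$ can be written as
\[
 \begin{pmatrix}S_1&T_1\\S_2&T_2\end{pmatrix}
\]
with $S_1$ nonsingular or empty. The Schur complement $T_2-S_2S_1^{-1}T_1$ has size at most $c+1$. Its entries lie in $\frac12\mathbb Z$ and are $O_N(1)$. By Cramer's rule its inverse has entries at most $N^{O(c+1)}$. The block inversion formula gives the same bound for the whole submatrix. Now apply Lemma~\ref{lem:hoffman}.
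\end{proof}

Theorem~\ref{thm:core} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:core}.

\begin{proof}[Proof of Corollary~\ref{cor:subexp}]
We use a standard consequence of Weyl's dimension formula. A nontrivial irreducible representation of a simple group of rank $r$ has dimension $\Omega(r)$ if its degree is one, $\Omega(r^2)$ if its degree is two, and $\Omega(r^3)$ in all other cases.

Consider an irreducible summand of dimension at most $N$, and let $c_2$ be a sufficiently large absolute constant. The factors of rank greater than $c_2N^{1/3}$ that act nontrivially on it must be classical, with degrees adding up to at most two. At most $\log N$ other simple factors act nontrivially. Hence the core rank is $O(N^{1/3}\log N)$. The result follows from Lemma~\ref{lem:core} and Theorem~\ref{thm:main}.
\end{proof}

\end{document}
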